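\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Rational maps from products to the moduli of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical rigidity theorems for families of varieties over a curve
keep the positions of the singular fibres fixed. We show that for K3
surfaces of large degree and Picard number one this is unnecessary.
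It follows that the moduli space of polarised K3 surfaces of large
degree is not dominated by a product of varieties of smaller dimension,
and that a complex function field carries only finitely many
non-isotrivial K3 surfaces of this kind, whatever their bad reduction.
We also exclude domination by a product for all but finitely many
irreducible congruence quotients of any bounded symmetric domain of
rank at least two.
\end{abstract}

\section{Introduction}

Let $L$ be an even lattice of signature $(2,n)$, $n\ge3$, and let
$\cD_L$ be a connected component of
\[
\{[w]\in\PP(L_\CC)\mid (w,w)=0,\ (w,\bar w)>0\}.
\]
Write $\Gamma_L$ for the group of isometries of $L$ that preserve
$\cD_L$ and act trivially on $L^\vee/L$. The quotient
$\cF_L=\Gamma_L\backslash\cD_L$ is quasi-projective \cite{BB}. For
$L=2U\oplus2E_8(-1)\oplus\langle-2d\rangle$ it is the coarse moduli
space $\cF_{2d}$ of K3 surfaces with a primitive nef and big class of
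degree $2d$.

A variety is \emph{dominated by a product} if it receives a dominant
rational map from a product of varieties of smaller dimension. (All
varieties here are complex and irreducible.) Grothendieck asked whether
every variety is dominated by a product of curves, and Serre gave a
counterexample inside an abelian variety \cite{GS}. Deligne \cite{D1}
and Schoen \cite{Sch} found obstructions in the Hodge structure on the
cohomology. We study the problem for modular varieties. Here it is a
question of rigidity: if $C$ and $T$ are curves, a rational map
$C\times T\dashrightarrow\cF_{2d}$ is a deformation of a family of K3
surfaces over the fixed base $C$.

There is a well developed theory of such deformations when the set of
singular fibres is also fixed. It is due to Faltings \cite{Fa} for
abelian varieties, to Noguchi \cite{No} for locally symmetric varieties
and to Saito and Zucker \cite{SZ} for K3 surfaces. For a rational map,
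however, the discriminant is an arbitrary curve in $C\times T$. The
singular fibres move, and these theorems do not apply. Indeed
$\cF_{2d}$ is unirational for small $d$. It is of general type for
$d>61$ \cite{GHS}, but so is a product of curves of genus two.

\begin{introthm}\label{A}
There is an effectively computable $d_0$ with the following property.
If $d\ge d_0$, then every rational map
$A\times B\dashrightarrow\cF_{2d}$ whose image contains a K3 surface of
Picard number one factors through one of the two projections.

In particular $\cF_{2d}$ is not dominated by a product, and neither is
any subvariety that is not contained in a Noether--Lefschetz divisor.
\end{introthm}

Some condition on the image is needed, since the sublattice $2U$ gives
a generically finite map from a product of two $j$-lines to every
$\cF_{2d}$. Theorem~\ref{A} leads to a finiteness theorem of
Shafarevich type in which nothing is assumed about bad reduction.

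\begin{introthm}\label{B}
Let $K$ be the function field of a complex curve. Up to isomorphism
there are only finitely many non-isotrivial K3 surfaces over $K$ of
geometric Picard number one and degree at least $2d_0$.
\end{introthm}

The constant $d_0$ does not depend on $K$. The proof gives a very large
value, which we have not tried to optimise. A version of
Theorem~\ref{A} holds for every $L$ of large determinant
(Theorem~\ref{orth}). For dominant maps we can go beyond orthogonal
groups.

\begin{introthm}\label{C}
Let $\cD$ be a bounded symmetric domain of rank at least two. For all
but finitely many conjugacy classes of irreducible congruence lattices
$\Gamma<\Aut(\cD)^0$, every dominant rational map
$A\times B\dashrightarrow\Gamma\backslash\cD$ factors through one of
the two projections. If $\cD$ has no factor of rank one, the word
``congruence'' may be omitted.
\end{introthm}

For example, only finitely many Hilbert modular surfaces are dominated
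by a product of curves, although all of them are uniformised by a
product of discs.

The proofs compare two numbers attached to a curve in a modular
variety: its degree, and the number of points at which it has
non-trivial local monodromy. In Section~\ref{wronskians} we use a
Wronskian to show that a curve which moves in a product has many such
points.

In Section~\ref{singular} we show that a generic curve in $\cF_L$ has
few of them if $|\det L|$ is large. In the presence of a large level
structure, bounds of this kind for the cusps go back to Nadel \cite{Na}
and Hwang and To \cite{HT}; see also \cite{BT}. We have no level
structure, and we must count elliptic points as well. We treat both
kinds of point with one function, a sum of Kudla's Green functions
\cite{Ku}.

In Section~\ref{jacobians} we prove Theorem~\ref{C}. There the Green
function is replaced by a cusp form of low weight that vanishes on the
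fixed loci. Forms with such properties were used in \cite{GHS} to
produce pluricanonical forms. We need the ratio of the weight to the
order of vanishing to be arbitrarily small. Theorems~\ref{A}
and~\ref{B} are proved in Section~\ref{K3}.

\section{Period maps and Wronskians}\label{wronskians}

Let $\cD$ be the bounded symmetric domain of a real semisimple group
$G$. We fix a complex representation $V$ of $G$, of dimension $r$, and
an equivariant embedding $\cD\subset\PP(V)$. We assume that the
tautological line bundle has an invariant norm $\|w\|$ whose curvature
\[
\omega=-dd^c\log\|w\|^2,\qquad dd^c=\tfrac{i}{2\pi}\partial\bar\partial,
\]
is positive. For $\cD_L$ we take $V=L_\CC$ and $\|w\|^2=(w,\bar w)$.

Let $\Gamma<G$ be an arithmetic lattice acting faithfully on $\cD$. Put
$Y=\Gamma\backslash\cD$, and let $Y^\circ$ be the image of the points
with trivial stabiliser. A morphism $\phi$ from a smooth variety to
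$Y^\circ$ lifts to a map from the universal cover to $\cD$, with
monodromy in $\Gamma$. The \emph{span} of $\phi$ is the subspace of $V$
spanned by the image of the lift. It is invariant under the monodromy.
If $\phi$ is not constant then the monodromy is infinite, because
bounded holomorphic functions on an algebraic variety are constant. We
use the same terms for rational maps whose image meets $Y^\circ$.

By a \emph{curve in $Y$} we mean a non-constant rational map
$f\colon C\dashrightarrow Y$, with $C$ a smooth projective curve, whose
image meets $Y^\circ$. A point of $C$ is \emph{singular} for $f$ if the
local monodromy is non-trivial. At all other points the lift extends
holomorphically, since $\cD$ is a bounded convex domain. Put
\[
s(f)=\#\{\text{singular points of }f\},\qquad \deg f=\int_Cf^*\omega>0.
\]
By the Schwarz lemma, holomorphic maps from the disc to $\cD$ are
uniformly Lipschitz for the invariant metrics. In particular $\deg f$
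is finite. It equals the degree on $C$ of the ample $\QQ$-line bundle
$\lambda$ that extends the tautological bundle to the Baily--Borel
compactification $Y^*$ \cite{Mu}.

Let $U\subset V$ be a subspace of dimension $m$, and fix a generator
$\mathbf e$ of $\bigwedge^mU$. The Wronskian $h$ of a holomorphic
function $w(t)$ with values in $U$ is defined by
\[
w\wedge w'\wedge\dots\wedge w^{(m-1)}=h\,\mathbf e.
\]
Multiplying $w$ by a function multiplies $h$ by the $m$th power of that
function. So $|h|/\|w\|^m$ depends only on the map $[w]$ to $\cD$.

\begin{lemma}\label{cauchy}
Fix $z_0\in\cD$. There is a constant $c$ such that, for every
holomorphic map $z=[w]\colon\{|t|<\rho\}\to\cD\cap\PP(U)$,
\[
|h(0)|\,\|w(0)\|^{-m}\le c\,e^{c\,\dist(z(0),z_0)}\rho^{-\binom m2}.
\]
\end{lemma}

\begin{proof}
Let $g\in G$ be the transvection taking $z(0)$ to $z_0$. The operator
norm of $g^{-1}$ on $V$ is at most exponential in $\dist(z(0),z_0)$. By
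the Schwarz lemma, $gz$ maps the disc $|t|\le\rho/2$ into a fixed
compact subset of $\cD$. Scale $w$ so that $gw$ is the pull-back of a
fixed trivialisation of the tautological bundle on $\cD$. Then
$\|w(0)\|$ is a fixed number, and Cauchy's estimates give
$gw^{(j)}(0)=O(\rho^{-j})$. Hence
$h(0)\,g\mathbf e=O(\rho^{-\binom m2})$, and we apply $g^{-1}$.
\end{proof}

Let $x$ be a coordinate centred at a singular point of a curve in $Y$.
On a sector, the Schwarz lemma gives
$\dist(z(x),z_0)=O(\log\log|x|^{-1})$. So the exponential factor in
Lemma~\ref{cauchy} is $|x|^{-o(1)}$ there.

In the next two statements we assume that the monodromy acts on the
span $U$ with determinant of absolute value one. This is true if $U=V$,
and also if $V=L_\CC$ and $U$ is non-degenerate.

\begin{theorem}\label{criterion}
Let $C$ and $T$ be smooth projective curves, and let
$\phi\colon C\times T\dashrightarrow Y$ have span $U$ of dimension $m$.
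Suppose that $\phi$ depends on the first variable, and that
$\phi(x,\cdot)$ has span $U$ for some $x\in C$. Then for very general
$t\in T$ the curve $f_t=\phi(\cdot,t)$ satisfies
\[
2\deg f_t\le(m-1)\,s(f_t).
\]
\end{theorem}

\begin{proof}
Let $t_0\in T$ be very general, and let $t$ be a coordinate on a small
disc $T_0$ centred at $t_0$. On $C\times T_0$, the map $\phi$ is a
morphism to $Y^\circ$ outside finitely many disjoint graphs
$x=x_i(t)$. The monodromy around such a graph is the local monodromy of
$f_{t_0}$ at $x_i(0)$. If it is trivial, the lift $[w]$ extends across
the graph. So we keep only the $s(f_{t_0})$ graphs through singular
points.

Let $h$ be the Wronskian of $w$ with respect to $t$. It is not
identically zero, because $\phi(x,\cdot)$ spans $U$ for some $x$. As
$t_0$ is very general, $h$ is not identically zero on $t=0$ either.
The function
\[
u(x)=\log\big(|h(x,0)|^2\,\|w(x,0)\|^{-2m}\big)
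\]
is single-valued away from the singular points, by the assumption on
the determinant. There it satisfies $dd^cu\ge m\,f_{t_0}^*\omega$.

Centre the coordinate $x$ at a singular point $x_i(0)$. We have
$|x_i(t)|\le M|t|$ for some $M>0$, so the disc
$\{x\}\times\{|t|<|x|/M\}$ misses the graphs when $x$ is small.
Lemma~\ref{cauchy} gives
\[
u(x)\le\Big(\binom m2+o(1)\Big)\log|x|^{-2}.
\]
Thus $dd^cu$ extends to a measure on $C$ whose mass at each singular
point is at least $-\binom m2$. Its total mass is zero, so
$m\deg f_{t_0}\le\binom m2s(f_{t_0})$.
\end{proof}

The genus of $C$ does not appear, because we differentiated in the
direction of $T$. Differentiating along $C$ gives the usual Pl\"ucker
form of the Arakelov inequality.

\begin{proposition}\label{arakelov}
If $C$ has genus $g$ and $f\colon C\dashrightarrow Y$ is a curve whose
span has dimension $m$, then $2\deg f\le(m-1)(2g-2+s(f))$.
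\end{proposition}

\begin{proof}
The Wronskian with respect to a local coordinate $x$ on $C$ transforms
as a section of the $\binom m2$th power of $K_C$. Near a singular point
Lemma~\ref{cauchy} applies with $\rho=|x|$. Choosing a smooth metric on
$K_C$ and arguing as above, we get
$m\deg f\le\binom m2(2g-2+s(f))$.
\end{proof}

\section{Singular points of curves in $\cF_L$}\label{singular}

In this section $r=n+2$ and $\Delta=|\det L|$. We assume $\Delta>2^r$.
Then $-1\notin\Gamma_L$, so $\Gamma_L$ acts faithfully. Each point
$[w]\in\cD_L$ defines a Hodge structure of weight two on $L_\QQ$. We
call the point \emph{generic} if no non-zero vector of $L$ is
orthogonal to $w$ and, in case $n$ is even, every Hodge endomorphism of
$L_\QQ$ is a scalar. The generic points of $\cF_{2d}$ are the K3
surfaces of Picard number one.

\begin{theorem}\label{few}
There are effectively computable constants $c_n$ and $\Delta_n$ such
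that, if $\Delta\ge\Delta_n$, every curve $f$ in $\cF_L$ that passes
through a generic point satisfies
\[
s(f)\le c_n\,\Delta^{-1/(nr)}\deg f.
\]
\end{theorem}

\begin{proof}
In Proposition~\ref{total} we attach to each singular point $p$ a
number $\nu_p$, with $\sum\nu_p\le2\deg f$. By
Propositions~\ref{finite} and~\ref{infinite}, each $\nu_p$ is at least
a constant multiple of $\Delta^{1/(nr)}$ when $\Delta$ is large.
\end{proof}

\subsection{The span}

\begin{lemma}\label{span}
Let $S$ be a smooth variety, and let $\phi\colon S\to\cF_L^\circ$ be a
non-constant morphism whose image contains a generic point. Then the
span $U$ of $\phi$ is non-degenerate and defined over $\overline\QQ$.
If $T$ is a curve through a very general point of $S$ and $\phi|_T$ is
not constant, then $\phi|_T$ has span $U$, and its monodromy is
irreducible on $L_\QQ$.
\end{lemma}

\begin{proof}
Let $E$ be the algebra of endomorphisms of $L_\QQ$ that respect the
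Hodge structure at every point of the universal cover of $S$. A very
general point of $S$ is generic and has endomorphism algebra $E$. The
same then holds at a very general point of $T$.

The Hodge structure at such a point is simple and has $h^{2,0}=1$. By
Zarhin's theorem \cite{Za}, $E$ is a totally real field or a CM field,
and in the first case the Hodge group is the restriction of scalars $H$
of the special orthogonal group of the $E$-quadratic space $L_\QQ$.
Either $r$ is odd or $E=\QQ$, so $E$ is totally real. It acts on $w$
through a fixed real embedding. Let $U'\subset L_\CC$ be the
corresponding eigenspace, which is non-degenerate and defined over
$\overline\QQ$. It contains $w$ and $\bar w$, and its dimension is odd
or equal to $r\ge5$. Hence $\dim U'$ is $3$ or at least $5$. So $H$ is
almost simple over $\QQ$, and acts irreducibly on $U'$ and on $L_\QQ$.

The identity component of the Zariski closure of the monodromy of
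$\phi|_T$ is normal in $H$ \cite[Theorem~1]{An}. It is non-trivial, so
it is $H$. The span of $\phi|_T$ is a non-zero $H$-invariant subspace
of $U'$, and therefore equals $U'$. Since $U\subset U'$, we have
$U=U'$.
\end{proof}

\subsection{A Green function}

For $v\in L_\RR$ and $z=[w]\in\cD_L$ put
\[
R=R(v,z)=\frac{2|(v,w)|^2}{(w,\bar w)},\qquad |v|_z^2=2R-(v,v).
\]
Thus $R$ is the square of the projection of $v$ to the positive plane
of $z$, and $|v|_z$ is the Euclidean norm attached to $z$. Following
Kudla \cite{Ku}, for $v\ne0$ we consider
\[
\xi(v,z)=e^{\pi(v,v)}\int_{2\pi R}^\infty e^{-x}\,\frac{dx}x .
\]
The standard bounds for the exponential integral give
\begin{equation}\label{bounds}
\frac{e^{-\pi|v|_z^2}}{1+2\pi R}\le\xi(v,z)
\le e^{-\pi|v|_z^2}\log\Big(1+\frac1{2\pi R}\Big).
\end{equation}
We have $dd^c\log R=[v^\perp]+\omega$, where $v^\perp$ is the divisor
$(v,w)=0$. By the chain rule,
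\begin{equation}\label{green}
\begin{gathered}
dd^c\xi(v,\cdot)=\theta(v)-e^{\pi(v,v)}[v^\perp],\\
\theta(v)=e^{-\pi|v|_z^2}
\big(iR\,\partial\log R\wedge\bar\partial\log R-\omega\big).
\end{gathered}
\end{equation}
The smooth form $\theta(v)$ is the Schwartz form of Kudla and Millson
\cite{KM}, and $\theta(0)=-\omega$.

We rescale $L$ to have covolume one. Put $a=\Delta^{-1/(2r)}$ and
$\Lambda=aL$, so that $\Lambda^\vee=a^{-1}L^\vee$. We write $\sum'$ for
the sum over $\Lambda\setminus\{0\}$ plus the sum over
$\Lambda^\vee\setminus\{0\}$.

\begin{lemma}\label{poisson}
$\sum'\theta(v)=2\omega$.
\end{lemma}

\begin{proof}
A tangent vector at $[w]$ is given by a vector $\eta=\eta_1+i\eta_2$,
with $\eta_1$ and $\eta_2$ real and orthogonal to $w$. We have
$\partial\log R(\eta)=(v,\eta)/(v,w)$. So, up to a factor independent
of $v$, the value of $\theta(v)$ on $(\eta,\bar\eta)$ is
\[
\sum_{j=1}^2\big(4\pi(v,\eta_j)^2-|\eta_j|_z^2\big)\,e^{-\pi|v|_z^2}.
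\]
The Fourier transform fixes $e^{-\pi x^2}$ and changes the sign of
$(4\pi x^2-1)e^{-\pi x^2}$. Both functions are even, so the signs in
the bilinear form play no role, and the Fourier transform of $\theta$
is $-\theta$. Poisson summation gives
$\sum_\Lambda\theta+\sum_{\Lambda^\vee}\theta=0$. The two terms with
$v=0$ contribute $-2\omega$.
\end{proof}

Define $\Xi(z)=\sum'\xi(v,z)\in[0,\infty]$. This function is
$\Gamma_L$-invariant. If $p$ is a singular point of a curve $f$ and $t$
is a coordinate centred at $p$, put
\[
\nu_p=\liminf_{t\to0}\ \Xi(f(t))\big/\log|t|^{-2}.
\]

\begin{proposition}\label{total}
If $f$ passes through a generic point, then $\sum_p\nu_p\le2\deg f$.
\end{proposition}

\begin{proof}
We first check that the series converges in $L^1$ on a small closed
disc in $C$ over which $f$ has a lift $[w(t)]$. Fix a Euclidean norm
$|\cdot|$ on $L_\RR$. By Lemma~\ref{span}, the span $U$ has a basis
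$u_1,\dots,u_m$ whose coordinates in a basis of $L$ are algebraic
integers. If $0\ne v\in L^\vee$, then some $(v,u_j)$ is non-zero, since
$f$ passes through a generic point. It is an algebraic integer whose
conjugates are $O(|v|)$. So its absolute value is at least $c|v|^{-b}$,
with $b,c>0$ independent of $v$.

The functions $(v,w(t))$ lie in a finite-dimensional space of
holomorphic functions, isomorphic to the dual of $U$. By Jensen's
formula, the $L^1$ norm of $\log|\cdot|$ is bounded on the unit sphere
of this space. Hence by \eqref{bounds} the integral of $\xi(v,z(t))$
over the disc is $O(e^{-c'|v|^2})$, for some $c'>0$ and all non-zero
$v$ in $\Lambda$ or $\Lambda^\vee$. This proves convergence.

By \eqref{green} and Lemma~\ref{poisson} we now have
$dd^c(\Xi\circ f)\le2f^*\omega$ away from the singular points. Near a
singular point $p$, choose a subharmonic potential $q$ of the finite
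measure $2f^*\omega$. Then $\Xi\circ f-q$ is superharmonic on a
punctured disc and bounded below. It therefore extends to a
superharmonic function, whose Riesz mass at $p$ is at least $\nu_p$.
So $dd^c(\Xi\circ f)\le2f^*\omega-\sum\nu_p[p]$ on $C$, and we
integrate.
\end{proof}

By Borel's lemma \cite[(4.5)]{Sc}, the eigenvalues of a local monodromy
$\gamma$ are roots of unity. Since $\gamma$ is an integral matrix of
size $r$, there is an integer $e$, depending only on $r$, such that
$\gamma^e$ is unipotent. In the rest of this section $\ll$ and $\gg$
hide effectively computable constants that depend only on $n$.

\subsection{Finite monodromy}

\begin{lemma}\label{short}
Suppose that $1\ne\gamma\in\Gamma_L$ fixes $[w]\in\cD_L$. Then there is
a non-zero $v$ in $\Lambda$ or $\Lambda^\vee$ with $(v,w)=0$ and
$|(v,v)|\ll\Delta^{-2/(nr)}$. In particular, generic points have
trivial stabiliser.
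\end{lemma}

\begin{proof}
As $\gamma$ has finite order, $L_\QQ$ is the orthogonal direct sum of
the kernel $I$ and the image of $\gamma-1$. Let $S\ne0$ be the
intersection of $L$ with the image. It is primitive, so $L^\vee$
projects onto $S^\vee$. Since $\gamma$ acts trivially on $L^\vee/L$, we
get $(\gamma-1)S^\vee=(\gamma-1)L^\vee\subset S$. Hence
\[
|\det S|=[S^\vee:S]\le\big|\det\big((\gamma-1)|_{S_\QQ}\big)\big|\le2^r.
\]

If $\gamma w=w$, then $S$ is orthogonal to $w$ and is negative
definite. By Minkowski's theorem it contains a vector $u\ne0$ with
$|(u,u)|\ll1$. Then $v=au$ has $|(v,v)|\ll\Delta^{-1/r}$, which is
enough.

If $\gamma w\ne w$, then $I$ is orthogonal to $w$, so it is negative
definite of dimension at most $n$. The projection of $L$ to $I$ has
determinant $\pm\Delta/\det S$, and its dual is $L^\vee\cap I$. As
$\Delta>2^r$, we have $I\ne0$. Minkowski's theorem gives
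$0\ne u\in L^\vee\cap I$ with $|(u,u)|\ll\Delta^{-1/n}$. Then
$v=a^{-1}u$ has $|(v,v)|\ll\Delta^{1/r-1/n}=\Delta^{-2/(nr)}$.
\end{proof}

\begin{proposition}\label{finite}
If the monodromy at a singular point $p$ has finite order and $\Delta$
is large, then $\nu_p\gg\Delta^{1/(nr)}$.
\end{proposition}

\begin{proof}
The lift $z$ is a holomorphic function of $t^{1/e}$, and $z(0)$ is
fixed by the monodromy. Take $v$ as in Lemma~\ref{short}. Then
$R(v,z(t))=O(|t|^{2/e})$. So for each integer $j\ne0$,
\[
\xi(jv,z(t))\ge\tfrac1e\exp\big(\pi j^2(v,v)\big)\log|t|^{-2}-O(1).
\]
All terms of $\Xi$ are positive, and so
\[
e\,\nu_p\ge\sum_{j\ne0}\exp\big(-\pi j^2|(v,v)|\big)
\ge|(v,v)|^{-1/2}-1,
\]
the last step by Poisson summation.
\end{proof}

\subsection{Infinite monodromy}

\begin{proposition}\label{infinite}
If the monodromy $\gamma$ at $p$ has infinite order, then
$\nu_p\gg\Delta^{1/r}$.
\end{proposition}

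\begin{proof}
Write $t=\exp(2\pi i\tau)$ and $y=\operatorname{Im}\tau$, so that
$\log|t|^{-2}=4\pi y$. The element $\delta=\gamma^e\ne1$ is unipotent,
and $z(\tau+e)=\delta z(\tau)$. For large $y$ the Schwarz lemma gives
$\dist(z,\delta z)\ll1/y$, where $z=z(\tau)$.

With respect to $|\cdot|_z$, the singular values of $\delta$ are
therefore $\exp(\pm\alpha_1)$, $\exp(\pm\alpha_2)$ and $1$, with
$|\alpha_i|\ll1/y$. So the Hilbert--Schmidt norm satisfies
$\|\delta\|^2-r\ll y^{-2}$. In a suitable unitary basis $\delta$ is
triangular with diagonal entries $1$, whence
$\|\delta-1\|^2=\|\delta\|^2-r$. The same applies to $\delta^{-1}$, and
we obtain $\|\delta-\delta^{-1}\|\ll1/y$.

The non-zero operator $\delta-\delta^{-1}$ is skew and maps $L^\vee$ to
$L$. It thus defines an element $\beta\in\bigwedge^2L$ with
$|\beta|_z\ll1/y$. Let $2j$ be its rank. Then $\beta^{\wedge j}$ is a
non-zero integer multiple of a generator of $\bigwedge^{2j}M$, for a
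primitive sublattice $M\subset L$ of rank $2j$. Hence for large $y$ the
covolume of $aM\subset\Lambda$ with respect to $|\cdot|_z$ is
$\ll(a^2/y)^j\le a^2/y$.

A Euclidean lattice of rank $k$ and covolume $\mu$ has at least
$2^{-k}\vol(\mathbb B^k)/\mu$ points in the unit ball $\mathbb B^k$, by
Blichfeldt's principle. So $\Lambda$ has $\gg y/a^2$ non-zero vectors
with $|v|_z\le1$. By \eqref{bounds}, each contributes $\gg1$ to
$\Xi(z)$. Thus $\Xi(z)\gg\Delta^{1/r}y$.
\end{proof}

\section{Jacobians of cusp forms}\label{jacobians}

Now let $\cD$ be any bounded symmetric domain of dimension $n\ge2$. Let
$G=\Aut(\cD)^0$, and let $\Gamma<G$ be an irreducible arithmetic
lattice. For $\cD\subset\PP(V)$ we take the anticanonical embedding of
the compact dual. Then $V$ is irreducible, the tautological bundle is
$K_\cD$, and $\omega=dd^c\log\mathcal B(z,z)$, where $\mathcal B$ is
the Bergman kernel. A modular form of weight $k$ is an invariant
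section of $K_\cD^{\otimes k}$.

A point $z$ is \emph{$\rho$-thin} if $\dist(z,\gamma z)<\rho$ for some
$\gamma\ne1$ in $\Gamma$. We say that $Y$ is
\emph{$(\rho,\eta)$-thick} if the $\rho$-thin points make up a
proportion at most $\eta$ of its volume.

\begin{proposition}\label{thick}
For each $\varepsilon>0$ there are $\rho,\eta>0$, depending only on
$\cD$ and $\varepsilon$, with the following property. If $Y$ is
$(\rho,\eta)$-thick, there is a proper Zariski closed subset
$Z\subset Y$ such that $s(f)\le\varepsilon\deg f$ for every curve $f$
in $Y$ that is not contained in $Z$.
\end{proposition}

Fix a large weight $k$, depending only on $\cD$, and let $(f_i)$ be an
orthonormal basis of the cusp forms of weight $k$. For each set $I$ of
$n+1$ indices, the Rankin--Cohen--Ibukiyama Jacobian
\[
J_I=\det\big(f_i,\partial_1f_i,\dots,\partial_nf_i\big)_{i\in I}
\]
is a cusp form of weight $l=(n+1)k+1$. Its order of vanishing at a
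point of a curve in $Y$ is a rational number, defined by regarding a
power of $J_I$ as a section of a line bundle on $Y^*$.

\begin{lemma}\label{order}
There is $c>0$, depending only on $\cD$, such that $\ord_pJ_I\ge c$ for
all $I$ and every singular point $p$ of a curve in $Y$.
\end{lemma}

\begin{proof}
Suppose that the monodromy $\gamma$ has finite order. At the limit
point of the lift, take coordinates $x_j$ on which $\gamma$ acts by
$\exp(2\pi ia_j)$, with $0\le a_j<1$. Along the curve
$x_j\in t^{a_j}\CC\{t\}$. So it is enough to bound the weighted order
of $J_I$ when $x_j$ has weight $a_j$.

The weights of all monomials in the $f_i$ are congruent modulo $1$ to
one number $b\in[0,1)$. Hence $(\sum a_jx_j\partial_j-b)f_i$ has
weighted order at least $1$. Let $a_j$ be the least non-zero weight. A
column operation shows that $x_jJ_I$ has order at least $1$, so $J_I$
has order at least $1-a_j>0$. A positive order is at least $a_j$. Thus
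the order is at least $\frac12$.

If $\gamma$ has infinite order, then $p$ maps to the boundary of $Y^*$,
so $\ord_pJ_I>0$. In this case $\Gamma$ is not cocompact, and hence it
preserves a lattice in the Lie algebra of $G$. So $\gamma^e$ is
unipotent for some $e$ that depends only on $\cD$. After a base change
of degree $e$, the pull-back of $\lambda$ is the canonical extension of
the tautological bundle \cite{Mu,Sc}, which is a line bundle. Therefore
$\ord_pJ_I\ge1/e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
Up to a constant factor, the reproducing kernel of the cusp forms is a
Poincar\'e series:
\[
\sum_if_i(z)\overline{f_i(z')}
=\text{const}\cdot\sum_{\gamma\in\Gamma}
\mathcal B(\gamma z,z')^k\,j(\gamma,z)^k,
\]
where $j$ is the Jacobian determinant. Put $H=\sum|f_i|^2$. The
Cauchy--Binet formula gives
\[
Q:=\sum_I|J_I|^2=H^{n+1}\det\big(\partial_\mu\bar\partial_\nu\log H\big).
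\]

Take a point that is not $\rho$-thin, and move it to the origin of the
bounded realisation of $\cD$. Let $O$ be a fixed small ball around the
origin. The kernel $\mathcal B$ is bounded on $\cD\times O$. For large
$\rho$ the sets $\gamma O$, $\gamma\ne1$, are disjoint, and their total
Euclidean volume tends to zero as $\rho\to\infty$. By the mean value
inequality, so does $\sum_{\gamma\ne1}|j(\gamma,z)|^2$, uniformly near
the origin. Hence the Poincar\'e series tends to $\mathcal B(z,z')^k$
near the origin, with all derivatives and uniformly in $\Gamma$. Now
$\det(\partial_\mu\bar\partial_\nu\log\mathcal B)$ is a constant
multiple of $\mathcal B$. It follows that, as $\rho\to\infty$,
\begin{equation}\label{curv}
dd^c\log Q\longrightarrow l\omega
\quad\text{uniformly at the points that are not $\rho$-thin.}
\end{equation}

Let $\pi\colon W\to Y^*$ be a resolution on which the rational map
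defined by the $J_I$ is a morphism. Put $P=l\pi^*\lambda$ and write
$P=M+F$, where $M$ is the pull-back of the hyperplane class and the
effective $\QQ$-divisor $F$ is the fixed part. Both $P$ and $M$ are
nef. We have $P^n=\int_Y(l\omega)^n$ by \cite{Mu}, while $M^n$ is the
integral of the non-negative form $(dd^c\log Q)^n$ over $\{Q\ne0\}$.
Given $\kappa\in(0,1)$, we can therefore use \eqref{curv} to choose
$\rho$ and $\eta$ so that
\[
(1-\kappa)P^n\le M^n\le M^{n-1}P\le P^n.
\]

Let $\sigma$ be the largest number such that $M-\sigma P$ is
pseudo-effective. Diskant's inequality for nef and big classes
\cite[Theorem~F]{BFJ} states that
\[
(M^{n-1}P)^{\frac n{n-1}}-M^n\,(P^n)^{\frac1{n-1}}
\ge\Big((M^{n-1}P)^{\frac1{n-1}}-\sigma(P^n)^{\frac1{n-1}}\Big)^n.
\]
Hence $\sigma\ge(1-\kappa)^{1/(n-1)}-\kappa^{1/n}$. Let $c$ be as in
Lemma~\ref{order}, and take $\kappa$ so small that
$1-\sigma<c\varepsilon/l$. Since $(1-\sigma)P-F$ is pseudo-effective,
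the class $c\varepsilon\,\pi^*\lambda-F$ is big. Represent it by an
effective $\QQ$-divisor. Let $Z$ contain the images in $Y$ of this
divisor, of $F$ and of the exceptional locus of $\pi$.

A curve $f\colon C\dashrightarrow Y$ that is not contained in $Z$ lifts
to $W$. By Lemma~\ref{order},
\[
c\,s(f)\le\sum_p\min_I\ord_pJ_I=F\cdot C\le c\varepsilon\deg f.\qedhere
\]
\end{proof}

\begin{theorem}\label{dominant}
There are $\rho,\eta>0$, depending only on $\cD$, such that if $Y$ is
$(\rho,\eta)$-thick then every dominant rational map
$\phi\colon A\times B\dashrightarrow Y$ factors through a projection.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{thick} with $\varepsilon=1/r$, where
$r=\dim V$. Suppose that $\phi$ factors through neither projection.
Choose a smooth dense open set $S\subset A\times B$ which is mapped to
$Y^\circ\setminus Z$, and on which $d\phi$ is non-zero along both
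factors. After shrinking $A$, the map $S\to A$ is a topological fibre
bundle with connected fibres $S_a$.

As $\phi$ is dominant, its monodromy group has finite index in
$\Gamma$. The monodromy group $N$ of $S_a$ is an infinite normal
subgroup of it. By the Borel density theorem the Zariski closure of $N$
is normal in $G$. It is all of $G$, because an irreducible lattice
meets each proper normal subgroup trivially. So $N$ acts irreducibly on
$V$.

By the Lefschetz theorem for fundamental groups, a general complete
intersection curve $T$ in $S_a$ has monodromy group $N$, and hence span
$V$. Choose $b\in T$, and a curve $C\subset A$ through $a$ on which
$\phi(\cdot,b)$ is not constant. Replace $C$ and $T$ by smooth
projective models. For very general $t$, Theorem~\ref{criterion} and
Proposition~\ref{thick} give
\[
2\deg f_t\le(r-1)\,s(f_t)\le\deg f_t,
\]
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
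The lattices in question are arithmetic, by the theorem of Margulis. We
use two results on Benjamini--Schramm convergence. Let $G$ have rank at
least two, and let $(\Gamma_i)$ be a sequence of pairwise non-conjugate
irreducible lattices. Then for each $\rho$ the proportion of
$\rho$-thin points in $\Gamma_i\backslash\cD$ tends to zero, provided
that $G$ has property (T) \cite[Theorem~1.5]{ABB} or that the
$\Gamma_i$ are congruence lattices \cite{Le}. The group $G$ has
property (T) if $\cD$ has no factor of rank one. So in both cases
Theorem~\ref{dominant} applies to all but finitely many conjugacy
classes.
\end{proof}

Theorem~\ref{dominant} also holds for the ball. It applies there, for
instance, to almost all members of a descending chain of normal
subgroups of finite index with trivial intersection.

\section{Application: families of K3 surfaces}\label{K3}

We return to orthogonal groups.

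\begin{theorem}\label{orth}
Let $L$ be an even lattice of signature $(2,n)$, $n\ge3$. If $|\det L|$
exceeds an effectively computable bound depending only on $n$, then
every rational map $\phi\colon A\times B\dashrightarrow\cF_L$ whose
image contains a generic point factors through a projection.
\end{theorem}

\begin{proof}
By Theorem~\ref{few} we may choose the bound so that
\begin{equation}\label{small}
s(f)\le\tfrac1r\deg f
\end{equation}
for every curve $f$ through a generic point, where $r=n+2$.

Suppose that $\phi$ factors through neither projection. At a very
general point $(a,b)$, the value of $\phi$ is generic and $d\phi$ is
non-zero along both factors. By Lemma~\ref{short} this value lies in
$\cF_L^\circ$. Restricting to general curves through $a$ and $b$, we
may assume that $A=C$ and $B=T$ are smooth projective curves.

By Lemma~\ref{span}, the span of $\phi$ is non-degenerate, and it is
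also the span of $\phi(x,\cdot)$ for very general $x$. So
Theorem~\ref{criterion} applies. For very general $t$ the curve $f_t$
passes through a generic point and satisfies
$2\deg f_t\le(r-1)s(f_t)$. This contradicts \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Theorem~\ref{orth} with $n=19$ and $|\det L|=2d$. We choose
$d_0$ so that \eqref{small} holds for all $d\ge d_0$.

A subvariety that lies in no Noether--Lefschetz divisor contains a
point of Picard number one, as there are only countably many such
divisors. By induction on the number of factors, a dominant rational
map to it from a product factors through a single factor. That factor
cannot have smaller dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $K=\CC(C)$, with $C$ smooth and projective of genus $g$. A surface
$X$ as in the theorem, of degree $2d$, gives a curve
$f\colon C\to\cF_{2d}^*$ through a generic point. Since $d>1$, the
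surface $X_{\overline K}$ has no non-trivial automorphism
\cite[Chapter~15]{Hu}. So $f$ determines $X$ up to $K$-isomorphism. By
Proposition~\ref{arakelov} and \eqref{small} we have
$\deg f\le10(2g-2)+\frac12\deg f$, that is,
\begin{equation}\label{height}
\deg f\le40(g-1).
\end{equation}

First fix $d$. The morphisms $C\to\cF_{2d}^*$ that satisfy
\eqref{height} form a scheme of finite type. Suppose that $f$ lay on an
irreducible curve $T$ in this scheme. The map $C\times T\to\cF_{2d}^*$
would then depend on both variables, contrary to Theorem~\ref{A}. So
$f$ is an isolated point, and there are finitely many $f$ for each $d$.

It remains to bound $d$. If $s(f)\ge1$, then Theorem~\ref{few} and
\eqref{height} give $(2d)^{1/399}\le40c_{19}(g-1)$.

If $s(f)=0$, then $L$ underlies a polarised variation of Hodge
structure on the whole of $C$. Deligne's finiteness theorem \cite{D2}
says that only finitely many rational representations of $\pi_1(C)$ of
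a given rank arise from integral polarised variations. Fix one of them
that occurs for some $X$. It is irreducible by Lemma~\ref{span}, so the
image of $\QQ[\pi_1(C)]$ in its endomorphisms is a simple algebra. The
augmentation ideal has non-zero image, and therefore maps onto this
algebra. Hence some element of the augmentation ideal of
$\ZZ[\pi_1(C)]$ acts as a non-zero integer $N$, which depends only on
the rational representation. The monodromy is trivial on $L^\vee/L$,
so $NL^\vee\subset L$. As $L^\vee/L$ is cyclic of order $2d$, we
conclude that $2d$ divides $N$.
\end{proof}

\end{document}
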